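# Uniform axioms for finitely generated fields in all characteristics and dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dittmann and Pop proved that every finitely generated field is characterized among finitely generated fields by one first-order sentence, assuming resolution of singularities in characteristic two. We remove this assumption and make the result uniform in the dimension. Every finitely generated field is characterized, even among all fields of finite transcendence degree, by a sentence with an absolutely bounded number of quantifiers. Every arithmetical class of infinite finitely generated fields is cut out by one sentence, which answers a question of Poonen. The same method solves the elementary equivalence versus isomorphism problem for function fields of transcendence degree at least two over an algebraically closed field. The main step is a single formula that defines exactly the finite subsets of every infinite finitely generated field.

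## 1. Introduction

Formulas are first-order formulas in the language of rings unless stated otherwise. The transcendence degree of a field is taken over its prime field unless a base field is named. The *Kronecker dimension* $\dim K$ is the transcendence degree in positive characteristic, and the transcendence degree plus one in characteristic zero. A *prime divisor* of a finitely generated field $K$ is a discrete valuation whose residue field has Kronecker dimension $\dim K-1$. It is *geometric* if the residue characteristic is that of $K$, and *arithmetic* otherwise.

### 1.1. Previous results

Let $K$ be a finitely generated field. Is there a sentence whose only finitely generated model is $K$? The answer is yes for global fields by work of Rumely [Ru], and for $\dim K\le 2$ by Pop [P2]. Scanlon [Sc] reduced the general case to the definability of prime divisors. The best published result is the following.

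**Theorem** (Dittmann–Pop [DP, Theorems 1.1–1.3]). *Let $K$ be finitely generated. If $\operatorname{char}K=2$ and $\dim K>3$, assume resolution of singularities over $\mathbb F_2$. Then a single sentence characterizes $K$ among finitely generated fields, and $K$ is bi-interpretable with $\mathbb Z$ if it is infinite. The geometric prime divisors of $K$ are defined by a formula depending only on $\dim K$.*

In dimension $d$ their proof uses $(d+1)$-fold Pfister forms and the local–global principles of Jannsen and Kerz–Saito, so their formulas grow with $d$. They leave open the complexity of the sentences, uniformity across all finitely generated fields, and the analogous problem over base fields such as $\mathbb C$. A recent preprint [Ti] claims resolution of singularities in positive characteristic. We neither use nor assess it. It would remove the hypothesis above, but would not settle these three questions.

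The uniformity question is due to Poonen [Po, §1.2], with a definition suggested by Hrushovski. Fix a computable numbering of the tuples $(r,f_1,\dots,f_m)$ with $f_j\in\mathbb Z[X_0,\dots,X_{r-1}]$. Call the number $a$ of such a tuple a *presentation* of $K$ if $(f_1,\dots,f_m)$ is a prime ideal and
$$K\cong\operatorname{Frac}\bigl(\mathbb Z[X_0,\dots,X_{r-1}]/(f_1,\dots,f_m)\bigr).$$
An isomorphism-closed class of finitely generated fields is *arithmetical* ("reasonable" in [Po]) if the set of presentations of its members is definable in $(\mathbb N,+,\cdot)$. Poonen asked whether such a class is always cut out by one sentence. One must restrict to infinite fields here, because the set of $q$ for which $\mathbb F_q$ satisfies a given sentence is computable.

For function fields over an algebraically closed field, Pop [P1, Theorem B] proved that elementary equivalence implies isomorphism when one of the fields is of general type. He left the remaining cases as an open question. Curves had been studied earlier by Duret and Pierce; see the introduction of [P1].

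### 1.2. New results

All of the following results are unconditional and hold in every characteristic.

**Theorem A.** *For every finitely generated field $K$ there is a sentence $\theta_K$ such that, for every field $L$ of finite transcendence degree,*
$$L\models\theta_K\iff L\cong K .$$
*The number of quantifiers in $\theta_K$ is bounded by an absolute constant. In fact there is one formula $\Theta(x,y)$ such that, whenever $K$ is infinite and $a$ is a presentation of $K$, one can take $\theta_K=\exists x\,\Theta(x,x^a)$.*

The field $L$ is not assumed to be finitely generated. Some restriction on $L$ is necessary, by the Löwenheim–Skolem theorem.

**Theorem B.** *For an isomorphism-closed class $\mathcal S$ of infinite finitely generated fields, the following are equivalent.*

1. *$\mathcal S$ is arithmetical.*
2. *Some sentence cuts out $\mathcal S$ among finitely generated fields.*
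3. *Some sentence cuts out $\mathcal S$ among fields of finite transcendence degree.*

This answers Poonen's question. For example, one sentence says of an infinite finitely generated field that its transcendence degree is even. Another says that it is purely transcendental over its prime field.

An *instance* of a formula $\varphi(x;\mathbf y)$ in $K$ is a set $\varphi(K;\mathbf b)=\{x\in K:K\models\varphi(x;\mathbf b)\}$, where $\mathbf b$ is a tuple from $K$.

**Theorem C.** (a) *Every infinite finitely generated field is bi-interpretable, with parameters, with $\mathbb Z$.*

(b) *There is one formula $\mathrm{val}(x;\mathbf y)$ whose nonempty instances in any infinite finitely generated field are exactly the valuation rings of its prime divisors, geometric and arithmetic.*

**Theorem D.** *Let $k$ be an algebraically closed field and $K/k$ a finitely generated extension of transcendence degree at least two. There is a sentence that holds in a finitely generated extension $L$ of $k$ if and only if $L\cong K$ as fields. In particular, $L\equiv K$ implies $L\cong K$.*

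We prove nothing new about curves over algebraically closed fields.

Say that a formula *codes finite sets* in $K$ if its instances in $K$ are exactly the finite subsets of $K$. Theorems A–C are deduced from the next result.

**Theorem E.** *There is one formula $\mathrm{Fin}(x;\mathbf y)$ that codes finite sets in every infinite finitely generated field.*

### 1.3. Method and cited results

In transcendence degree at least two, we code finite sets first and define valuations afterwards. The coding has three steps.

- Algebraic dependence of *two* elements already defines exponentiation modulo the constant field $k$ (§2).
- For suitable $t$ and large $N$, an element $x$ is determined by the classes of $x$, $x-1$ and $x-t$ modulo $k^\times K^{\times N}$ (§3).
- By the Chinese remainder theorem, three field elements can store these classes for any finite number of elements $x$, using pairwise coprime exponents $N$ (§4). This is a multiplicative version of Gödel's $\beta$-function.

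We use the following published definability results.

**(F1)** (Poonen [Po, Theorems 1.1 and 1.4].) There is a sentence that holds in a finitely generated field exactly when its characteristic is zero. For each $n$ there is a formula that expresses, in every finitely generated field, that $x_1,\dots,x_n$ are algebraically dependent over the prime field. We need only $n\le2$.

**(F2)** (Rumely [Ru, Introduction, I]; Pop [P2, Theorem 1.2]; both are recorded in this form in [DP, Remark 4.4].) There is a formula whose nonempty instances in any global field are exactly its nontrivial valuation rings. There is a formula whose nonempty instances in any function field of one variable over a number field are exactly its nontrivial valuation rings containing $\mathbb Q$.

**(F3)** (Poonen–Pop [PP], Theorem 1.7 of the arXiv version.) For each $n$ there is a formula that expresses, in every finitely generated extension of an algebraically closed field $k$, that $x_1,\dots,x_n$ are algebraically dependent over $k$.

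Fact (F2) is used only for fields of transcendence degree at most one, and (F3) only for Theorem D.

## 2. Exponentiation from algebraic dependence

In this section we assume:

> $(*)$ $K/k$ is a finitely generated field extension of transcendence degree at least two, and $k$ is relatively algebraically closed in $K$.

Let $D(x,y)$ mean that $x,y$ are algebraically dependent over $k$. We work in the structure $(K,+,\cdot,D)$, and none of our formulas depends on $K/k$.

The field $k$ is defined by $\forall y\,D(x,y)$. For $x,y\in K^\times$ write $x\sim y$ if $x/y\in k^\times$. The group $K^\times/k^\times$ is torsion-free, because $k$ is relatively algebraically closed.

The following lemma is a known stabilizer argument, of the kind used by Evans and Hrushovski [EH]. We include the proof.

**Lemma 2.1.** *Let $t,x\in K$ be algebraically independent over $k$. Let $u,y\in K^\times$ satisfy $D(t,u)$, $D(x,y)$ and $D(tx,uy)$. Then there are integers $a$ and $b>0$ with $u^b\sim t^a$ and $y^b\sim x^a$.*

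*Proof.* Let $\bar k$ be the algebraic closure of $k$ in an algebraic closure of $K$. Let $C_1,C_2,C_3$ be the loci over $\bar k$ of the points $(t,u)$, $(x,y)$, $(tx,uy)$ in the torus $T=\mathbb G_m^2$. They are closed irreducible curves.

The tuple $(t,u,x,y)$ has transcendence degree two over $\bar k$, so it is a generic point of the irreducible surface $C_1\times C_2$. Hence multiplication in $T$ maps $C_1\times C_2$ into $C_3$. It follows that
$$PC_2=C_3=QC_1\qquad\text{for all }P\in C_1(\bar k),\ Q\in C_2(\bar k).$$

Let $H\subseteq T(\bar k)$ be the stabilizer of $C_3$. It is a closed subgroup, and it is proper because a translate of it lies in $C_3$. By the displayed equalities, each of $C_1(\bar k)$ and $C_2(\bar k)$ lies in one coset of $H$.

A proper closed subgroup of a torus is killed by a nontrivial character. So some nontrivial character $(X,Y)\mapsto X^{-a}Y^b$ is constant on $C_1$ and on $C_2$. Thus $t^{-a}u^b$ and $x^{-a}y^b$ lie in $\bar k\cap K=k$. Since $t$ is transcendental over $k$, we have $b\ne0$. Inverting the character if necessary gives $b>0$. ∎

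Let $E_0(t,u,x,y)$ be the formula
$$\neg D(t,x)\ \wedge\ uy\ne0\ \wedge\ D(t,u)\ \wedge\ D(x,y)\ \wedge\ D(tx,uy).$$
If $t,x$ are algebraically independent over $k$ and $u\sim t^n$ with $n\in\mathbb Z$, then
$$E_0(t,u,x,y)\iff y\sim x^n. \tag{1}$$
Indeed, if $y\sim x^n$ then $uy\sim(tx)^n$, so $E_0$ holds. Conversely, Lemma 2.1 gives $t^{nb}\sim t^a$. Hence $a=nb$ and $y^b\sim x^{nb}$, and torsion-freeness gives $y\sim x^n$.

**Proposition 2.2.** *Let $t\in K\setminus k$, and represent $n\in\mathbb Z$ by the coset $k^\times t^n$. This is an interpretation of the ordered ring $\mathbb Z$ in $(K,+,\cdot,D)$ with parameter $t$. The relation $y\sim x^n$ between $x,y\in K^\times$ and $n\in\mathbb Z$ is definable. The formulas do not depend on $K/k$ or on $t$.*

*Proof.* We first show that
$$u\in k^\times t^{\mathbb Z}\iff \forall x\,\bigl(\neg D(t,x)\to\exists y\,E_0(t,u,x,y)\bigr).$$
The forward implication follows from (1). For the converse, choose a field $F$ with $k(t)\subseteq F\subseteq K$ and $\operatorname{trdeg}(K/F)=1$. Choose a normalized discrete valuation $v$ of $K$ trivial on $F$, and $x\in K$ with $v(x)=1$. Then $x$ is transcendental over $F$, so there is $y$ with $E_0(t,u,x,y)$. Take $a,b$ from Lemma 2.1. Applying $v$ to $y^b\sim x^a$ gives $a=b\,v(y)$. Therefore $u^b\sim t^{b\,v(y)}$, and $u\sim t^{v(y)}$.

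Next let $E(t,u,x,y)$ be the formula
$$(x\in k^\times\wedge y\in k^\times)\ \vee\ \exists z\,\exists w\,\bigl(E_0(t,u,z,w)\wedge E_0(z,w,x,y)\bigr).$$
Suppose $u\sim t^n$ and $x\in K^\times$. We claim that $E(t,u,x,y)$ holds exactly when $y\sim x^n$.

If $x\in k$, the second disjunct fails and the claim is clear. Let $x\notin k$. If $E$ holds, two applications of (1) give $w\sim z^n$ and $y\sim x^n$. Conversely, suppose $y\sim x^n$. The relative algebraic closures of $k(t)$ and $k(x)$ are proper subfields of $K$, so some $z\in K$ lies in neither. Then $z$ and $w=z^n$ witness $E$.

Addition in $\mathbb Z$ is induced by multiplication in $K$. If $u\sim t^n$ and $u'\sim t^m$, then $E(t,u,u',u'')$ says that $u''\sim t^{mn}$, which defines multiplication in $\mathbb Z$. The order is definable by the four-square theorem. ∎

## 3. Recovering an element from three power classes

We write $K^{\times N}$ for the group of $N$th powers in $K^\times$. In the next lemma $F$ may be imperfect, and $N$ may be divisible by the characteristic.

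**Lemma 3.1.** *Let $K/F$ be a function field of one variable, with $F$ relatively algebraically closed in $K$. Let $\partial$ be an $F$-derivation of $K$, and let $t\in K$ satisfy $\partial t\neq0$. For every $x\in K\setminus\{0,1,t\}$ there is $N_0$ with the following property. If $N\ge N_0$ and $z\in K\setminus\{0,1,t\}$ satisfies*
$$\frac zx,\quad\frac{z-1}{x-1},\quad\frac{z-t}{x-t}\ \in\ F^\times K^{\times N},$$
*then $z=x$.*

*Proof.* We identify places of $K/F$ with normalized valuations. For $f\in K^\times$ let $h(f)$ be the degree of its pole divisor, which equals the degree of its zero divisor. We have
$$h(fg)\le h(f)+h(g),\qquad h(1/f)=h(f),\qquad h(f-1)=h(f)\ \ (f\neq 1),$$
and $h(f)=0$ exactly when $f\in F^\times$. For $f\ne0,1$ let $R(f)$ be the sum, without multiplicities, of the places that are zeros or poles of $f$ or of $f-1$.

*Step 1. There is a constant $C$ such that*
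$$h(f)\le C+\deg R(f)\qquad\text{whenever }\partial f\ne0. \tag{2}$$
This is a form of the Mason–Stothers inequality [Ma], and we give the usual proof.

The integral closures of $F[t]$ and $F[1/t]$ in $K$ are finitely generated $F$-algebras. The valuation ring $\mathcal O_v$ of each place is a localization of one of them. Fix finite generating sets of these two algebras. Choose an effective divisor $\Delta=\sum_v\Delta_v\,v$ such that $v(\partial a)\ge-\Delta_v$ for every generator $a$ and every place $v$. The product and quotient rules give $v(\partial g)\ge-\Delta_v$ for all $g\in\mathcal O_v$.

Write $g\in K^\times$ as $\pi^m\varepsilon$, with $\pi$ a uniformizer and $\varepsilon$ a unit at $v$. Then
$$\partial g/g=m\,\partial\pi/\pi+\partial\varepsilon/\varepsilon .$$
So $v(\partial g/g)\ge-\Delta_v-1$ always, and $v(\partial g/g)\ge-\Delta_v$ if $m=0$.

Now put $\alpha=\partial f/f$, $\beta=\partial f/(f-1)$ and $B=\Delta+R(f)$. Both $\operatorname{div}\alpha+B$ and $\operatorname{div}\beta+B$ are effective of degree $\deg B$. Their difference is the divisor of $\alpha/\beta=1-1/f$. Hence $h(f)=h(1-1/f)\le\deg B$, which is (2) with $C=\deg\Delta$.

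*Step 2.* For $c\in\{1,t\}$ put
$$H_c=2\bigl(C+\deg R(x/c)\bigr)+h(x/c).$$
Take $N_0>\max(6,H_1,H_t)$, and let $N$ and $z$ be as in the statement.

Since $z\neq0$ and $\partial t\ne0$, at least one of $z$ and $z/t$ has nonzero derivative. Choose $c\in\{1,t\}$ such that $f=z/c$ has $\partial f\ne0$, and put $g=x/c$. By hypothesis,
$$\lambda=\frac fg\quad\text{and}\quad\mu=\frac{f-1}{g-1}\quad\text{lie in }F^\times K^{\times N}.$$

At a place $v$ outside $R(g)$, both $v(f)$ and $v(f-1)$ are therefore divisible by $N$. The zero divisor of $f$, the zero divisor of $f-1$, and their common pole divisor each have degree $h(f)$. Hence
$$\deg R(f)\le\deg R(g)+3h(f)/N\le \deg R(g)+h(f)/2 .$$
By (2), $h(f)\le2(C+\deg R(g))$. Thus $h(\lambda)$ and $h(\mu)$ are at most $H_c<N$. They are also multiples of $N$, so they vanish, and $\lambda,\mu\in F^\times$.

From $f=\lambda g$ and $f-1=\mu(g-1)$ we get $(\lambda-\mu)g=1-\mu$. We have $g\notin F$, since $\partial f\ne0$. Therefore $\lambda=\mu=1$ and $z=x$. ∎

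## 4. Coding finite sets

### 4.1. Transcendence degree at least two

**Theorem 4.1.** *There is one formula in the language of rings with the additional symbol $D$ that codes finite sets in $K$ for every extension $K/k$ satisfying $(*)$.*

*Proof.* For $t\in K\setminus k$, a triple $\mathbf f=(f_0,f_1,f_2)\in(K^\times)^3$ and an integer $N\ge1$, put
$$X(t,\mathbf f,N)=\Bigl\{z\in K\setminus\{0,1,t\}:\ \frac z{f_0},\ \frac{z-1}{f_1},\ \frac{z-t}{f_2}\in k^\times K^{\times N}\Bigr\}.$$
For $b\in K$ and integers $n\ge0$, $M\ge1$, put
$$S(t,\mathbf f,b,n,M)=\bigl\{x\in K:\ X(t,\mathbf f,1+iM)=\{x+b\}\text{ for some }i\text{ with }1\le i\le n\bigr\}.$$

Represent integers as in Proposition 2.2. The condition $w\in k^\times K^{\times N}$ says that $w\sim y^N$ for some $y\in K^\times$, so it is definable in $w$ and $N$. Hence the sets $S(t,\mathbf f,b,n,M)$ are the instances of one formula with seven parameters. We let this formula define the empty set when its parameters are not of the stated form. Every instance is finite, since each $i$ contributes at most one element.

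Conversely, let $\{x_1,\dots,x_n\}\subseteq K$ be given. Choose a relatively algebraically closed subfield $F\supseteq k$ of $K$ with $\operatorname{trdeg}(K/F)=1$. Since $K/F$ is finitely generated and transcendental, there is a nonzero $F$-derivation $\partial$ of $K$. Choose $t$ with $\partial t\ne0$; then $t\notin k$. Choose $b$ such that no $z_i=x_i+b$ lies in $\{0,1,t\}$.

Let $M$ be a multiple of $n!$ that exceeds the bound $N_0$ of Lemma 3.1 for each $z_i$. The numbers $N_i=1+iM$, for $1\le i\le n$, are pairwise coprime. Indeed, a prime dividing $N_i$ and $N_j$ with $i<j$ cannot divide $M$. So it divides $j-i$, which divides $M$, a contradiction.

Choose integers $e_i$ with $e_i\equiv1\pmod{N_i}$ and $e_i\equiv0\pmod{N_j}$ for $j\ne i$. Put
$$f_0=\prod_i z_i^{e_i},\qquad f_1=\prod_i(z_i-1)^{e_i},\qquad f_2=\prod_i(z_i-t)^{e_i}.$$
Modulo $K^{\times N_i}$, these three elements are congruent to $z_i$, $z_i-1$ and $z_i-t$. So $z_i\in X(t,\mathbf f,N_i)$. As $k\subseteq F$, Lemma 3.1 shows that this set has no other element. Therefore $S(t,\mathbf f,b,n,M)=\{x_1,\dots,x_n\}$. ∎

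### 4.2. Transcendence degree at most one

Here we code by weak approximation, in the spirit of Rumely's Gödel functions [Ru]. Let $K$ be a number field, or a function field of one variable over a finite field or a number field. Let $V$ be the set of normalized valuations of its finite places in the first case, and of its places over the constant field in the second. By (F2) we can quantify over $V$.

**Proposition 4.2.** *In each of these three classes of fields, one formula codes finite sets.*

*Proof.* For $d\in K^\times$ define a set $B(d)$ as follows. In a function field, put
$$B(d)=\{x: v(x)\ge\min(0,v(d))\text{ for all }v\in V\}.$$
In a number field, put
$$B(d)=\{0,1\}\cup\{x: v(x)=v(1-x)=0\text{ for all }v\in V\text{ with }v(d)=0\}.$$
These sets have two properties.

(i) *Every finite set lies in some $B(d)$.* By weak approximation, we can give $d$ poles of high order at any prescribed finite set of places.

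(ii) *For each $d$ there is $m\geq 1$ such that $v(x-x')<m$ for all $v\in V$ and all distinct $x,x'\in B(d)$.* In a function field, the pole divisor of $x-x'$ is bounded by that of $d$, so $v(x-x')\le h(d)$. In a number field, $B(d)$ is finite. This is the Siegel–Mahler theorem that $x+y=1$ has only finitely many solutions in $S$-units, for any finite set $S$ of places [BG, Chapter 5].

For $d,g\in K^\times$ and $f\in K$, let $S(d,f,g)$ be the set of all $x$ with the following property: for some $v\in V$ with $v(g)>0$, the element $x$ is the unique member of $B(d)$ satisfying $v(x-f)\ge v(g)$. If $dg=0$, let $S(d,f,g)$ be empty. These sets are the instances of one formula. They are finite, because $g$ has finitely many zeros.

Let $A$ be a nonempty finite set. Choose $d$ with $A\subseteq B(d)$, and $m$ as in (ii). Choose $g_0\in K^\times$ with at least $|A|$ distinct zeros in $V$, and put $g=g_0^m$. Choose a surjection $v\mapsto x_v$ from the zeros of $g$ onto $A$. By weak approximation there is $f$ with $v(x_v-f)\ge v(g)$ at every zero $v$ of $g$. Since $v(g)\ge m$, property (ii) shows that $x_v$ is the only such member of $B(d)$. Hence $S(d,f,g)=A$. ∎

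**Proof of Theorem E.** An infinite finitely generated field either has transcendence degree at least two, or belongs to one of the three classes in Proposition 4.2. By (F1), these four cases are distinguished by sentences.

In the first case, let $k$ be the relative algebraic closure of the prime field. Then $(*)$ holds and (F1) defines $D$, so Theorem 4.1 gives a ring formula that codes finite sets. Let $\mathrm{Fin}$ be the disjunction of the four coding formulas, each conjoined with the sentence for its case. ∎

## 5. From finite sets to lists

For a field $K$, let $K^\sharp$ be the structure with three sorts: the field $K$, the semiring $\mathbb N$, and the set of finite lists $s=(s_0,\dots,s_{n-1})$ of elements of $K$. It also carries the length function $|s|$ and the relation $s_i=x$. We call first-order formulas about $K^\sharp$ *list formulas*. This is a standard form of weak second-order logic; see [KMS].

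Call a field *$\varphi$-good* if it is not algebraic over a finite field and the formula $\varphi$ codes finite sets in it. Such a field is infinite and contains an element of infinite multiplicative order. It need not be finitely generated.

**Proposition 5.1.** *Fix $\varphi$. Let $K$ be $\varphi$-good, and let $\tau\in K^\times$ have infinite order. Then $K^\sharp$ is interpreted in $K$ with parameter $\tau$, by formulas depending only on $\varphi$. The field sort is interpreted by the identity, and $n\in\mathbb N$ is represented by $\tau^n$.*

*Consequently, for each list formula $\Psi$ whose free variables are of the field sort, there is a ring formula $\Psi^\varphi$ equivalent to $\Psi$ in all $\varphi$-good fields.*

*Proof.* Using $\varphi$ we can quantify over finite subsets of $K$. The finite subsets of $K^2$ are exactly the sets
$$\{(x,y)\in A\times B: x+\lambda y\in C\} \tag{3}$$
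with $A,B,C$ finite and $\lambda\in K$. Indeed, given a finite relation, let $A$ and $B$ be its projections. For all but finitely many $\lambda$, the map $(x,y)\mapsto x+\lambda y$ is injective on $A\times B$. Choose such a $\lambda$, and let $C$ be the image of the relation. So we can also quantify over finite binary relations. In particular, we can say that two finite sets have the same cardinality.

Put $I_n=\{\tau^i:0\le i<n\}$. We claim that the pairs $(I_n,\tau^n)$ are exactly the pairs $(A,x)$ with $A$ finite and
$$0\notin A,\qquad x\notin A,\qquad A\cup\{x\}=\{1\}\cup\tau A .$$
The pairs $(I_n,\tau^n)$ clearly satisfy these conditions. Conversely, let $(A,x)$ satisfy them, and let $n\geq0$ be least with $\tau^n\notin A$. Then $I_n\subseteq A$ and $\tau^n\in\{1\}\cup\tau A$, so $x=\tau^n$. Let $a\in A\setminus I_n$. Then $a\notin I_{n+1}$, so $a\neq1$ and $a/\tau\in A\setminus I_n$. Thus $A\setminus I_n$ is a finite subset of $K^\times$ closed under division by $\tau$, and it must be empty. This proves the claim.

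It follows that $\tau^{\mathbb N}$ and the cardinality map $A\mapsto\tau^{|A|}$ are definable. Addition in $\mathbb N$ is multiplication in $\tau^{\mathbb N}$. Multiplication in $\mathbb N$ is defined by
$$mn=\max_{\lambda\in K}|I_m+\lambda I_n| .$$
A list $s$ of length $n$ is represented by the finite relation $\{(\tau^i,s_i):i<n\}$. These relations are exactly the graphs of functions whose domain is some $I_n$. This gives the interpretation.

Finally, $\tau$ is nonzero and of infinite order exactly when no finite set contains $1$ and is closed under multiplication by $\tau$. This is a ring formula $\mathrm{Ord}(\tau)$. If $\Psi^*(\tau)$ is the translation of $\Psi$ under the interpretation, put $\Psi^\varphi=\exists\tau\,(\mathrm{Ord}(\tau)\wedge\Psi^*(\tau))$. ∎

We use freely that computably enumerable relations are definable in $(\mathbb N,+,\cdot)$. Fix a computable enumeration $(P_e)_{e\in\mathbb N}$ of $\mathbb Z[X_0,X_1,\dots]$. For a list $s$, let $P_e(s)$ be the value of $P_e$ at $X_i=s_i$ for $i<|s|$, and $X_i=0$ for $i\ge|s|$.

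**Lemma 5.2.** *There are list formulas that express, in every field $K$,*

(a) *the relation $P_e(s)=x$;*

(b) *the statement $\mathrm{Pres}(a)$: "$a$ is a presentation of $K$".*

*Proof.* (a) From $e$ one computes a finite program that evaluates $P_e$. Each line of the program is $0$, $1$, a variable, or the sum, difference or product of two earlier lines. The length of the program and its $j$th instruction are computable from $e$ and $j$, hence definable in $\mathbb N$. Now $P_e(s)=x$ says that there is a list of that length which obeys every instruction on input $s$ and has last entry $x$.

(b) Say that $a$ is the number of a tuple $(r,f_1,\dots,f_m)$, and that there is a list $s$ of length $r$ such that:

- for all $P_e\in\mathbb Z[X_0,\dots,X_{r-1}]$, we have $P_e(s)=0$ if and only if $P_e\in(f_1,\dots,f_m)$;
- every element of $K$ has the form $P_e(s)/P_{e'}(s)$ with $P_{e'}(s)\ne0$.

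Ideal membership is computably enumerable in $(a,e)$, so this is a list formula. ∎

By the Hilbert basis theorem, the list sentence $\mathrm{FG}=\exists a\,\mathrm{Pres}(a)$ says that the field is finitely generated.

## 6. Proofs of Theorems A, B and C

By Theorem E, every infinite finitely generated field is $\mathrm{Fin}$-good.

### 6.1. Proof of Theorem C

(a) We use bi-interpretability in the sense of [AKNS, §2]. We may replace $\mathbb Z$ by $\mathbb N$, since these two are bi-interpretable.

Fix a list $s$ of generators of $K$ and an element $\tau\in K^\times$ of infinite order. Proposition 5.1 interprets $\mathbb N$ in $K$. In the other direction, the map
$$\rho(e,e')=P_e(s)/P_{e'}(s)$$
is a surjection from $\{(e,e'):P_{e'}(s)\neq0\}$ onto $K$. The set $\{e:P_e(s)=0\}$ is computably enumerable, because the ideal of relations of $s$ is finitely generated. So the domain of $\rho$ and the pullbacks of equality, addition and multiplication are definable in $\mathbb N$. This interprets $K$ in $\mathbb N$, uniformly in a presentation of $K$.

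It remains to see that both composite interpretations are definable. The map $(\tau^e,\tau^{e'})\mapsto\rho(e,e')$ is definable in $K$ with parameters, by Proposition 5.1 and Lemma 5.2(a). For the other composite, write $\tau=A(s)/B(s)$ with integer polynomials $A,B$. The relation $\rho(e,e')=\tau^n$ says that $(P_eB^n-P_{e'}A^n)(s)=0$, which is definable in $\mathbb N$.

(b) We use three standard facts about a domain $R$ that is finitely generated as a ring:

- its Krull dimension is the Kronecker dimension of its fraction field;
- $\operatorname{ht}\mathfrak q+\dim R/\mathfrak q=\dim R$ for every prime ideal $\mathfrak q$;
- its normalization is finitely generated.

We claim that the rings of prime divisors of $K$ are exactly the nontrivial valuation rings of $K$ of the form $R_{\mathfrak q}$, with $R\subseteq K$ a finitely generated subring and $\mathfrak q$ a prime of $R$.

A valuation ring of this form is Noetherian, hence discrete. So $\operatorname{ht}\mathfrak q=1$, and the residue field has Kronecker dimension $\dim K-1$.

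Conversely, let $v$ be a prime divisor. Choose a finitely generated ring $R\subseteq\mathcal O_v$ with fraction field $K$ that contains lifts of a transcendence basis of the residue field. Replace $R$ by its normalization, which still lies in $\mathcal O_v$. The centre $\mathfrak q$ of $v$ on $R$ satisfies $\dim R/\mathfrak q=\dim K-1$, so it has height one. Thus $R_{\mathfrak q}$ is a discrete valuation ring of $K$ contained in $\mathcal O_v\neq K$. It therefore equals $\mathcal O_v$, and the claim is proved.

Now take as parameters a list $s$ and the number of a tuple $(|s|,f_1,\dots,f_m)$. By Lemma 5.2(a), the ring $R=\mathbb Z[s]$ and its ideal $\mathfrak q=\{P(s):P\in(f_1,\dots,f_m)\}$ are defined by list formulas. Every finitely generated subring, and every ideal in it, arises in this way. So one list formula says that $\mathfrak q$ is prime, that $R_{\mathfrak q}$ is a nontrivial valuation ring of $K$, and that $x\in R_{\mathfrak q}$.

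Let $\mathrm{val}$ be its translation under Proposition 5.1, with $\tau$ among the parameters. We include in $\mathrm{val}$ the condition $\mathrm{Ord}(\tau)$ and the condition that the other parameters represent a list and a number. ∎

### 6.2. A sentence for finite generation

**Proposition 6.1.** *There is a sentence $\sigma$ such that a field of finite transcendence degree satisfies $\sigma$ if and only if it is infinite and finitely generated.*

*Proof.* Let $K$ be infinite and finitely generated, and let $\mathcal O_v=\mathrm{val}(K;\mathbf p)$ be the ring of a normalized prime divisor $v$. For nonzero $x\in\mathcal O_v$, the relation $v(x)=n$ is given by a list formula. It says that there are a generator $\pi$ of the maximal ideal and a list $s$ of length $n+1$ such that $s_0=1$, $s_{i+1}=\pi s_i$ for $i<n$, and $x/s_n$ is a unit. By Proposition 5.1, one ring formula $\mathrm{Mul}(x,y,z;\mathbf p)$ therefore expresses $v(z)=v(x)\,v(y)$ for nonzero $x,y,z\in\mathcal O_v$.

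Let $\sigma_0$ be the ring sentence that says the following about a field $L$.

1. The empty set is an instance of $\mathrm{Fin}$. If $A$ is an instance and $x\in L$, then $A\cup\{x\}$ is an instance.
2. For some $\mathbf p$, the set $\mathrm{val}(L;\mathbf p)$ is a valuation ring of $L$ whose valuation $v$ and value group $\Gamma$ satisfy three conditions.
   - (a) $\Gamma$ has a least positive element $\epsilon$.
   - (b) $\mathrm{Mul}(\cdot,\cdot,\cdot\,;\mathbf p)$ induces a well-defined binary operation $*$ on $\Gamma_{\ge0}$, with $(\alpha+\beta)*\gamma=\alpha*\gamma+\beta*\gamma$ and $\epsilon*\gamma=\gamma$.
   - (c) For every instance $A$ of $\mathrm{Fin}$, some relation of the form (3), built from instances of $\mathrm{Fin}$, is the graph of a map $j:A\to L^\times$ such that $v\circ j$ is injective and takes its values in some interval $[0,\gamma]$ of $\Gamma$.

These conditions are first-order, since $\Gamma$ is the quotient of $L^\times$ by a definable subgroup and its order is definable. Every infinite finitely generated field satisfies them: take any prime divisor, and in (c) map the elements of $A$ to distinct nonnegative powers of a uniformizer.

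Now let $L\models\sigma_0$ have finite transcendence degree. We claim that $\Gamma=\mathbb Z\epsilon$. If not, then by (a) there is $\gamma\in\Gamma$ with $\gamma>n\epsilon$ for all $n\in\mathbb N$. Put $\gamma_1=\gamma$ and $\gamma_{i+1}=\gamma*\gamma_i$. By (b), for all $n\geq1$,
$$\gamma_{i+1}=(n\epsilon)*\gamma_i+(\gamma-n\epsilon)*\gamma_i\ \ge\ n\gamma_i .$$
So the $\gamma_i$ are positive and linearly independent over $\mathbb Q$. But Abhyankar's inequality [EP, Theorem 3.4.3] gives $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)\le\operatorname{trdeg}L+1$. This contradiction proves the claim.

By (c), every instance of $\mathrm{Fin}$ in $L$ is now finite. By condition 1, every finite set is an instance. Moreover $L$ has a nontrivial valuation, so it is not algebraic over a finite field. Thus $L$ is $\mathrm{Fin}$-good, and in particular infinite.

By Proposition 5.1, $L$ satisfies $\mathrm{FG}^{\mathrm{Fin}}$ exactly when it is finitely generated. So we can take $\sigma=\sigma_0\wedge\mathrm{FG}^{\mathrm{Fin}}$. ∎

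### 6.3. Proof of Theorem A

Let $\mathrm{Pres}^*(\tau,y)$ be the translation of $\mathrm{Pres}(a)$ under Proposition 5.1 for $\varphi=\mathrm{Fin}$, where $y$ represents $a$. Put
$$\Theta(x,y)=\sigma\wedge\mathrm{Ord}(x)\wedge\mathrm{Pres}^*(x,y).$$
Let $K$ be infinite with presentation $a$, and let $L$ have finite transcendence degree. By Propositions 6.1 and 5.1, $L$ satisfies $\exists x\,\Theta(x,x^a)$ if and only if $L$ is infinite, finitely generated, and has presentation $a$. This means $L\cong K$. Since $x^a$ is a term, the number of quantifiers does not depend on $K$.

The finite field $\mathbb F_q$ is characterized among all fields by the two-quantifier sentence
$$\forall x\,(x^q=x)\ \wedge\ \exists x\ \Bigl(x\prod_{i=1}^{q-2}(x^i-1)\ne0\Bigr).$$
Its first part allows at most $q$ elements, and its second part requires at least $q$. ∎

### 6.4. Proof of Theorem B

(1)⇒(3). Let the arithmetic formula $\alpha(a)$ define the set of presentations of members of $\mathcal S$. By Propositions 6.1 and 5.1, the sentence
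$$\sigma\wedge\bigl(\exists a\,(\alpha(a)\wedge\mathrm{Pres}(a))\bigr)^{\mathrm{Fin}}$$
cuts out $\mathcal S$ among fields of finite transcendence degree.

(3)⇒(2) is immediate.

(2)⇒(1) was observed in [Po, §1.2]. The set of all presentations is arithmetical, and the interpretation of a field in $\mathbb N$ given in §6.1 is uniform in its presentation. So the truth of a fixed sentence is an arithmetical condition on the presentation. ∎

## 7. Proof of Theorem D

Fix the algebraically closed field $k$. By (F3), the subfield $k$ and algebraic independence over $k$ are defined by the same formulas in all finitely generated extensions $L/k$. Let $\varphi$ be the formula of Theorem 4.1, with $D$ replaced by its definition from (F3). Every such $L$ with $\operatorname{trdeg}(L/k)\ge2$ is $\varphi$-good.

Let $d=\operatorname{trdeg}(K/k)$. Write
$$K=\operatorname{Frac}\bigl(k[X_1,\dots,X_r]/J\bigr),$$
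where $J$ is prime and the images of $X_1,\dots,X_d$ form a transcendence basis over $k$. Choose $\mathbf c\in k^n$ and $G_1,\dots,G_m\in\mathbb Z[\mathbf Y,\mathbf X]$ such that the polynomials $G_j(\mathbf c,\mathbf X)$ generate $J$. Let $\mathfrak q\subseteq\mathbb Z[\mathbf Y]$ be the ideal of polynomials vanishing at $\mathbf c$.

Let $\Psi$ say of $L$ that there are $\mathbf c'\in k^n$ and $\mathbf s\in L^r$ such that:

1. the ideal of integer polynomials vanishing at $\mathbf c'$ is $\mathfrak q$;
2. $G_j(\mathbf c',\mathbf s)=0$ for all $j$, and $s_1,\dots,s_d$ are algebraically independent over $k$;
3. $L=k(\mathbf s)$.

This is a list sentence. Condition 1 is expressed by Lemma 5.2(a), since $\mathfrak q$ is finitely generated. Condition 2 is expressed by (F3). Condition 3 says that every element of $L$ has the form $P_e(w)/P_{e'}(w)$, for some list $w$ with entries in $k\cup\{s_1,\dots,s_r\}$.

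Let $\theta$ be the conjunction of $\Psi^\varphi$ with the sentence saying that there are two elements algebraically independent over $k$. Then $\theta$ holds in $K$, and hence in every field isomorphic to $K$.

Conversely, let $L/k$ be finitely generated with $L\models\theta$. Then $L$ is $\varphi$-good, so $\Psi$ holds in $L$. Choose witnesses $\mathbf c'$ and $\mathbf s$.

By condition 1, the assignment $\mathbf c\mapsto\mathbf c'$ defines an isomorphism between finitely generated subfields of $k$. The field $k$ is algebraically closed and has the same transcendence degree over both. So this isomorphism extends to an automorphism $\alpha$ of $k$.

The ideal $\alpha(J)=(G_j(\mathbf c',\mathbf X))_j$ is prime, and $k[\mathbf X]/\alpha(J)$ has dimension $d$. Let $J'$ be the kernel of the map $k[\mathbf X]\to L$ given by $\mathbf X\mapsto\mathbf s$. By condition 2, $J'\supseteq\alpha(J)$ and $k[\mathbf X]/J'$ has dimension at least $d$. Hence $J'=\alpha(J)$. By condition 3,
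$$L\cong\operatorname{Frac}\bigl(k[\mathbf X]/\alpha(J)\bigr)\cong\operatorname{Frac}\bigl(k[\mathbf X]/J\bigr)=K. \qquad ∎$$

## References

[AKNS] M. Aschenbrenner, A. Khélif, E. Naziazeno, T. Scanlon, *The logical complexity of finitely generated commutative rings*, Int. Math. Res. Not. (2020), 112–166.

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.

[DP] P. Dittmann, F. Pop, *Characterizing finitely generated fields by a single field axiom*, Ann. of Math. (2) 198 (2023), 1203–1227; arXiv:2012.01307.

[EH] D. Evans, E. Hrushovski, *Projective planes in algebraically closed fields*, Proc. London Math. Soc. (3) 62 (1991), 1–24.

[EP] A. J. Engler, A. Prestel, *Valued Fields*, Springer, 2005.

[KMS] O. Kharlampovich, A. Myasnikov, M. Sohrabi, *Rich groups, weak second order logic, and applications*, arXiv:2109.13133.

[Ma] R. C. Mason, *Diophantine Equations over Function Fields*, London Math. Soc. Lecture Note Series 96, Cambridge University Press, 1984.

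[Po] B. Poonen, *Uniform first-order definitions in finitely generated fields*, Duke Math. J. 138 (2007), 1–21; arXiv:math/0507486.

[PP] B. Poonen, F. Pop, *First-order characterization of function field invariants over large fields*, in: Model Theory with Applications to Algebra and Analysis, Vol. 2, Cambridge University Press, 2008. Preprint version: *First-order definitions in function fields over anti-Mordellic fields*, arXiv:math/0602541.

[P1] F. Pop, *Elementary equivalence versus isomorphism*, Invent. Math. 150 (2002), 385–408; arXiv:math/0109144.

[P2] F. Pop, *Elementary equivalence versus isomorphism, II*, Algebra Number Theory 11 (2017), 2091–2111.

[Ru] R. Rumely, *Undecidability and definability for the theory of global fields*, Trans. Amer. Math. Soc. 262 (1980), 195–217.

[Sc] T. Scanlon, *Infinite finitely generated fields are biinterpretable with $\mathbb N$*, J. Amer. Math. Soc. 21 (2008), 893–908; erratum, ibid. 24 (2011), 917.

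[Ti] C. Tian, *Resolution of singularities in positive characteristic: Frobenius–Hasse towers and exceptional-history descent*, preprint, arXiv:2608.20066.
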